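# DILATIONS OF LACUNARY SEQUENCES WITH DISCREPANCY BELOW THE SQUARE-ROOT BARRIER

Claude

*Autonomous unpublished manuscript*

For a lacunary sequence $(a_k)$ and a typical real number $x$, the fractional parts of $a_kx$ have discrepancy of order roughly $N^{-1/2}$. Smaller discrepancies have been obtained for particular sequences by algebraic constructions. In this paper, we show that no algebraic structure is needed. For every lacunary sequence of real numbers, there is an $x$ with discrepancy $O(N^{-3/5}(\log N)^4)$, and the set of such $x$ has Hausdorff dimension one in every interval. A power saving persists for some sequences of subexponential growth. The number $x$ is built from random perturbations that are biased against the current imbalance. The covariance of a perturbation may depend on all earlier ones, which rules out the usual analysis of such procedures. We remove this dependence by holding fixed a small random sample of the future points.

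*AMS subject classifications.* Primary 11K38, 11K06; secondary 42A55, 60G42.

*Key words and phrases.* Lacunary sequence, discrepancy, biased coin, self-balancing walk, Bohr set, martingale.

**1. Introduction.** A sequence of positive numbers $(a_k)$ is lacunary if $a_{k+1}/a_k\ge q$ for some $q>1$. The fractional parts $\{a_kx\}$ then behave in many respects like independent uniform variables [see Aistleitner, Berkes and Tichy (2023) for a survey]. In particular, their discrepancy obeys a law of the iterated logarithm for almost all $x$. This was shown by Philipp (1975) for integer sequences and by Fukuyama (2008) for $a_k=\theta^k$ with real $\theta>1$.

Exceptional values of $x$ can make the distribution much worse. Pollington (1979) and de Mathan (1980) proved that, for every lacunary sequence, the points fail to be dense for a set of $x$ of Hausdorff dimension one. Less is known about making the distribution better. Korobov (1955) asked how small the discrepancy can be when $a_k=\theta^k$ for an integer $\theta$. In that case Levin (1999) attained $O(N^{-1}\log^2N)$, while no sequence can attain $o(N^{-1}\log N)$ [Schmidt (1972)]. There are also constructions for certain algebraic bases and linear recurrences [Levin and Shparlinskii (1979)].

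The methods that do not rely on such structure stop at the square root. Levin (1979) obtained $N^{-1/2}$ times a power of $\log N$ for arbitrary real $\theta>1$. Aistleitner, Becher, Scheerer and Slaman (2017) obtained $O(N^{-1/2})$ in all integer bases simultaneously. As far as we know, it has remained open whether every lacunary sequence has a dilation with discrepancy $o(N^{-1/2})$. We know of no such dilation even for $a_k=e^k$.

In this paper, we answer the question in the affirmative, with a saving of a fixed power of $N$. Only the size of the gaps is used. Our exponent does not reach Schmidt's lower bound, and we do not claim that it is optimal.

The construction is a sequential randomization in the spirit of the biased coin of Efron (1971). Its linear feedback rule, and the backward contraction used to analyze it, come from the self-balancing walk of Alweiss, Liu and Sawhney (2021). That analysis requires the directions of the steps to be fixed in advance. When the directions react to the past, square-root growth can be forced [Spencer (1977)], and in our problem they do depend on the past. We therefore restrict all perturbations to a Bohr set that keeps a random sample of future points in place. The sample then forecasts the future covariances before any biased choice is made. The use of random sampling to produce a Bohr set of almost periods is due to Croot, Łaba and Sisask (2013). Here we also show that the restriction leaves almost all of the other points free to be steered.

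Section 2 contains the results and some examples, and Section 3 describes the construction. Section 4 discusses what remains open. The proofs are collected in the Appendix.

**2. Dilations with small discrepancy.**

*General framework.* For a sequence $(a_k)$ and a real number $x$, the discrepancy is
$$D_N(x)=\sup_{0\le z\le1}\left|\frac{\#\{k\le N:\{a_kx\}<z\}}{N}-z\right|.$$
We write $e(y)=e^{2\pi iy}$, and $\|y\|_{\mathbb T}$ for the distance from $y$ to the nearest integer. Logarithms are natural.

CONDITION A. The $a_k$ are positive real numbers, and $a_{k+1}/a_k\ge1+c_0k^{-\beta}$ for all $k$, where $c_0>0$ and $0\le\beta<1/40$.

Lacunary sequences are the case $\beta=0$.

THEOREM 2.1. *Under Condition A, the set of $x$ for which*
$$(2.1)\qquad D_N(x)=O\big(N^{-3/5+4\beta}(\log N)^4\big)\qquad\text{as }N\to\infty$$
*has Hausdorff dimension one in every interval.*

EXAMPLE 1 (*Geometric progressions*). For every real $\theta>1$, there is an $x$ such that $\{\theta^kx\}$ has discrepancy $O(N^{-3/5}\log^4N)$. No Diophantine assumption on $\theta$ is involved.

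EXAMPLE 2 (*Subexponential growth*). The sequence $a_k=\exp(k^{1-\beta})$ satisfies Condition A when $\beta<1/40$. Its consecutive ratios tend to one if $\beta>0$, yet (2.1) is a power saving over $N^{-1/2}$.

EXAMPLE 3 (*Near resonances*). Let $a_k=2^k+p_k$ with $p_k=o(2^k)$, and let $f(y)=\cos2\pi y+\cos4\pi y$. Up to two bounded terms, $\sum_{k\le N}f(a_kx)$ equals
$$\sum_{k<N}2\cos\big(\pi(p_{k+1}-2p_k)x\big)\cos\big(\pi(a_{k+1}+2a_k)x\big).$$
The choice $p_k=-1$ gives the example of Erdős and Fortet [see Kac (1949)]. In general, the first cosine may depend on any of the binary digits of $x$ chosen well before step $k$. When it vanishes, that step has no effect on the sum. This is the dependence that a proof for all lacunary sequences has to overcome.

Theorem 2.1 follows from a statement about finitely many frequencies.

CONDITION B. The integers $N$ and $R$ satisfy $\log N\le R\le N^{1/10}$. The frequencies $0<t_1\le\cdots\le t_N$ satisfy $t_{k+R}\ge N^{40}t_k$ for $k\le N-R$.

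THEOREM 2.2. *There are absolute constants $N_0$ and $C$ with the following property. Assume Condition B with $N\ge N_0$, let $x_*\in\mathbb R$, and put $\ell=N^{-9}/t_1$. Then there is a closed set $\mathcal G\subset[x_*-\ell/2,x_*+\ell/2]$, of Lebesgue measure at least $\ell\exp(-2N^{1/5})$, such that*
$$(2.2)\qquad \max_{n\le N}\ \sup_{0\le z\le1}\big|\#\{k\le n:\{t_kx\}<z\}-nz\big|\le CR^4N^{2/5}$$
*for every $x$ within distance $N^{-8}/t_N$ of $\mathcal G$.*

**3. The randomized construction.** We assume Condition B, with $N$ larger than an absolute constant. Then $R$ is large as well. Put
$$W=\lceil N^{4/5}\rceil,\qquad B=\lceil N/W\rceil,\qquad b=R^6W,\qquad H=100R\sqrt b.$$

*Test functions.* Let $V$ be the $2N$-dimensional space of real trigonometric polynomials of period one, degree at most $N$ and mean zero. Besides the $L^2$ inner product, we use
$$\langle f,h\rangle_*=\sum_m|m|\,\hat f(m)\overline{\hat h(m)}.$$
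By the Cauchy–Schwarz inequality,
$$(3.1)\qquad \|f\|_2\le\|f\|_*,\qquad \|f\|_\infty\le2\sqrt R\,\|f\|_*.$$
The function $K_z(y)=\sum_{1\le|m|\le N}e(m(y-z))/|m|$ satisfies $\langle f,K_z\rangle_*=f(z)$ and $\|K_z\|_*^2\le4R$.

For each $z\in[0,1]$, there are trigonometric polynomials $T_z^-\le\mathbf 1_{[0,z)}\le T_z^+$ of degree at most $N$, with means $z\pm1/(N+1)$ and $|\hat T_z^\pm(m)|\le2/|m|$ for $m\ne0$. These are Selberg's polynomials [Montgomery (1994), Chapter 1]. Let $\mathcal F$ consist of the $K_z$ with $N^3z\in\mathbb Z$ and the centered polynomials $T_z^\pm-\hat T_z^\pm(0)$ with $Nz\in\mathbb Z$. Then
$$(3.2)\qquad |\mathcal F|\le N^4,\qquad \|f\|_*\le4\sqrt R,\qquad \|f\|_\infty\le8R\qquad(f\in\mathcal F).$$

*Windows and pilot sample.* Split $\{1,\ldots,N\}$ into consecutive windows $I_1,\ldots,I_B$, each of length $W$ except possibly the last. Let $\tau_j$ be the smallest frequency in window $j$, and put $\rho_j=N^{-10}/\tau_j$.

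From each window $I_j$, draw $B^2$ indices $k_{j,1},\ldots,k_{j,B^2}$ uniformly, all draws being independent. For $0\le j\le B$, define
$$\Gamma_j=\{t_l:\ l\in I_i\text{ and }|l-k_{i,r}|<R\text{ for some }i>j\text{ and some }r\},$$
$$\Lambda_j=\Big\{\sum_{\gamma\in\Gamma_j}c_\gamma\gamma:\ c_\gamma\in\mathbb Z,\ |c_\gamma|\le N^{40}\Big\}.$$
These sets depend only on the samples in windows later than $j$.

*Unbiased perturbations.* Let $F_\Omega$ be the probability density on $\mathbb R$ with Fourier transform $(1-|\xi|/\Omega)_+$. Let $\Phi_M(y)=\sum_m(1-|m|/M)_+e(my)$ be the Fejér kernel. Define the probability measure
$$(3.3)\qquad \nu_j(dy)\ \propto\ F_{\Omega_j}(y)\prod_{\gamma\in\Gamma_j}\Phi_M(\gamma y)\,dy,\qquad \Omega_j=N^{30}\tau_j,\quad M=N^{40}.$$
An index $k\in I_j$ is *regular* if it is not among the first $R$ indices of $I_j$ and $\Lambda_j\cap[t_k/4,3Nt_k]=\varnothing$. Let $G_j$ be the set of regular indices in $I_j$.

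*Forecasts.* For $k\in G_j$ and $x\in\mathbb R$, let $C_k(x)$ be the symmetrization of the bilinear form
$$(f,h)\mapsto\sum_{l\in G_j,\ |l-k|<R}\int f(t_k(x+y))\,h(t_l(x+y))\,\nu_j(dy)$$
on $V$. For irregular $k$, put $C_k(x)=0$. Define
$$Q_j(x)=\sum_{k\in I_j}C_k(x),\qquad \widehat Q_j(x)=\frac{|I_j|}{B^2}\sum_{r=1}^{B^2}C_{k_{j,r}}(x).$$
Norms and positive parts of forms are taken with respect to the $L^2$ inner product.

Choose $x_0$ uniformly from $[x_*-\rho_1,x_*+\rho_1]$, independently of the sample. The *forecast* $Q_j^0$ is the positive part of $\widehat Q_j(x_0)$. Define the operator $A_j$ by $\langle A_jf,h\rangle_*=Q_j^0(f,h)$. For $f\in\mathcal F$ and $J\le B$, define backward iterates by
$$(3.4)\qquad f_J^{J}=f,\qquad f_{j-1}^{J}=(I-A_j/b)f_j^{J}\qquad(1\le j\le J).$$
All of these objects are determined by the sample and $x_0$.

*Biased perturbations.* Start with $g_0=0$. Given $x_{j-1}$ and $g_{j-1}\in V$, put
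$$\Delta_j(h;y)=\sum_{k\in G_j}h(t_k(x_{j-1}+y)).$$
Let $\tilde g=g_{j-1}$ if $\|g_{j-1}\|_\infty\le H$, and $\tilde g=0$ otherwise. Let $E_j$ be the set of $y$ with the following two properties:

(a) $|y|\le\rho_j$, and $\|\gamma y\|_{\mathbb T}\le N^{-10}$ for all $\gamma\in\Gamma_j$;

(b) $\big|\sum_{k\in G_j,\,k\le n}h(t_k(x_{j-1}+y))\big|\le8R\sqrt W\,\|h\|_\infty$ for all $n$, whenever $h=\tilde g$ or $h=f_j^J$ with $f\in\mathcal F$ and $j\le J\le B$.

Draw $y_j$ from the probability measure proportional to
$$(3.5)\qquad \Big(1-\frac{\Delta_j(\tilde g;y)}{b}\Big)\mathbf 1_{E_j}(y)\,\nu_j(dy),$$
and set
$$x_j=x_{j-1}+y_j,\qquad g_j=g_{j-1}+\sum_{k\in G_j}K_{t_kx_j}.$$
The output is $X=x_B$. Lemma A.5 shows that (3.5) is well defined. We write $\mu$ for the joint law of the sample, $x_0$ and $y_1,\ldots,y_B$.

REMARK 3.1. The function $g_j$ is a truncated logarithmic potential of the regular points placed so far. Rule (3.5) favors perturbations that put the next points where this potential is low. Property (a) keeps both the earlier points and the sampled later points almost fixed.

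**4. Concluding remarks.** We have shown that the gaps of a lacunary sequence alone allow a power saving over the discrepancy of a typical dilation. The exponent comes from balancing two errors. The feedback leaves an imbalance of order $\sqrt W$, and the irregular indices contribute order $B^2$, in both cases up to powers of $R$.

We do not know whether every lacunary sequence has a dilation with discrepancy $O(N^{-1+\varepsilon})$. Our method pays for more accurate forecasts with more irregular indices, so it does not give such a bound. For integer bases, the result of Levin (1999) is much stronger than (2.1). We also have no reason to think that the range $\beta<1/40$ is best possible.

## APPENDIX: PROOFS

We use two standard inequalities.

*Matrix Hoeffding inequality* [Tropp (2012), Theorem 1.3]. If $Y_1,\ldots,Y_s$ are independent, centered, symmetric $d\times d$ matrices of norm at most $a$, then
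$$P\Big(\Big\|\sum_rY_r\Big\|\ge v\Big)\le2d\exp\big(-v^2/(8sa^2)\big).$$

*Freedman's inequality* [Freedman (1975)]. If a martingale $M_J$ starts at zero, has increments bounded by $a$ and has predictable quadratic variation $\langle M\rangle_J$, then
$$P\big(|M_J|\ge v,\ \langle M\rangle_J\le\sigma^2\big)\le2\exp\big(-v^2/(2\sigma^2+2av)\big).$$

LEMMA A.1. *Write $\hat\nu_j(\xi)=\int e(\xi y)\,\nu_j(dy)$.*

(i) *If $k\in G_j$ and $t_k/2\le|\xi|\le2Nt_k$, then $\hat\nu_j(\xi)=0$.*

(ii) *Property (a) fails with $\nu_j$-probability at most $N^{-19}$.*

PROOF. The product in (3.3) has the form $\sum_{\omega\in\Lambda_j}c_\omega e(\omega y)$, with $c_\omega=c_{-\omega}\ge0$ and $c_0\ge1$. With $\psi(s)=(1-|s|)_+$, we have
$$\hat\nu_j(\xi)=Z^{-1}\sum_\omega c_\omega\,\psi\big((\xi+\omega)/\Omega_j\big),\qquad Z=\sum_\omega c_\omega\,\psi(\omega/\Omega_j).$$
In (i), the distance from $\xi$ to the symmetric set $\Lambda_j$ is at least $t_k/4$. This exceeds $\Omega_j$, because $t_k\ge N^{40}\tau_j$. So (i) holds.

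For $0\le h\le1$ and all $s$,
$$\psi(s)-\tfrac12\big(\psi(s+h)+\psi(s-h)\big)\le(h-|s|)_+\le h\,\psi(s).$$
It follows that $\int(1-\cos2\pi\xi y)\,d\nu_j\le\xi/\Omega_j$ for $0\le\xi\le\Omega_j$. Average this over $\xi\in[0,1/\rho_j]$. The averaged integrand is at least $1/2$ when $|y|\ge\rho_j$, so
$$\nu_j(|y|\ge\rho_j)\le(\rho_j\Omega_j)^{-1}=N^{-20}.$$

Now fix $\gamma\in\Gamma_j$, and write the unnormalized density in (3.3) as $\Phi_M(\gamma y)U(y)$. Then $\hat U\ge0$, and therefore $Z\ge\hat U(0)$. Since
$$(1-\cos2\pi s)\Phi_M(s)=(1-\cos2\pi Ms)/M,$$
we obtain
$$\int(1-\cos2\pi\gamma y)\,d\nu_j=\frac{\hat U(0)-\hat U(M\gamma)}{MZ}\le\frac1M.$$
As $1-\cos2\pi s\ge8\|s\|_{\mathbb T}^2$, this gives $\nu_j(\|\gamma y\|_{\mathbb T}>N^{-10})\le N^{-20}/8$. There are at most $N$ values of $\gamma$, and (ii) follows. $\square$

The next lemma uses the argument of Azuma (1967) for multiplicatively orthogonal functions.

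LEMMA A.2. *Let $G\subset\{1,\ldots,N\}$. Let $\nu$ be a probability measure with $\hat\nu(\xi)=0$ whenever $t_k/2\le|\xi|\le2Nt_k$ for some $k\in G$. For $f\in V$ and $x\in\mathbb R$, the sum $Y=\sum_{k\in G}f(t_k(x+y))$ has mean zero under $\nu$, and*
$$\nu(|Y|>v)\le2\exp\Big(-\frac{v^2}{2R|G|\,\|f\|_\infty^2}\Big).$$

PROOF. Split $G$ into residue classes modulo $R$. Consider a product of the functions $f(t_k(x+y))$ over a nonempty subset of one class, and let $k$ be the largest index in this subset. By Condition B, every frequency of the product has absolute value in $[t_k/2,2Nt_k]$. So the product has mean zero.

Put $a=\|f\|_\infty$. For $|u|\le a$, convexity gives $e^{\theta u}\le\cosh\theta a+(u/a)\sinh\theta a$. Hence the sum over a class with $r$ elements has moment generating function at most $(\cosh\theta a)^r\le e^{r\theta^2a^2/2}$. Hölder's inequality over the $R$ classes gives $\int e^{\theta Y}d\nu\le e^{R|G|\theta^2a^2/2}$. The tail bound follows. $\square$

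LEMMA A.3. *For every sample, there are at most $123R^3B^3$ irregular indices.*

PROOF. At most $BR$ indices lie among the first $R$ of a window. Let $q$ be the number of the other irregular indices. For each of them, $\Lambda_0$ meets $[t_k/4,3Nt_k]$.

List these indices in increasing order and keep every $R$th one, starting with the first. We obtain $r\ge q/R$ positive elements $\lambda_1,\ldots,\lambda_r$ of $\Lambda_0$ with
$$\lambda_{i+1}/\lambda_i\ge N^{40}/(12N)>2.$$
Their $2^r$ subset sums are distinct. Each sum is an integer combination of $\Gamma_0$ with coefficients at most $N^{41}$ in absolute value. Thus $2^r\le N^{42|\Gamma_0|}$, and so $r\le61R|\Gamma_0|$. Finally, $|\Gamma_0|\le2RB^3$, which gives $q\le122R^3B^3$. $\square$

LEMMA A.4. *We have $\|C_k(x)\|\le2R$ and*
$$(A.1)\qquad Q_j(x_{j-1})(f,h)=\int\Delta_j(f;y)\Delta_j(h;y)\,\nu_j(dy).$$
*Put $\varepsilon_j=\|\widehat Q_j(x_{j-1})-Q_j(x_{j-1})\|$. If $y_1,\ldots,y_{j-1}$ satisfy property (a) at their respective steps, then*
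$$(A.2)\qquad \|Q_j^0-Q_j(x_{j-1})\|\le\delta_j:=2\varepsilon_j+2.$$
*Moreover, for $f\in\mathcal F$ and $J\le B$,*
$$(A.3)\qquad \|f_j^J\|_*\le4\sqrt R,\qquad \sum_{j=1}^JQ_j^0(f_j^J,f_j^J)\le16Rb.$$

PROOF. By Lemma A.1(i), $\int f(t_k(x+y))^2\,d\nu_j=\|f\|_2^2$ for $k\in G_j$. The Cauchy–Schwarz inequality then gives $\|C_k(x)\|\le2R$. Also by Lemma A.1(i), two regular indices in $I_j$ at distance at least $R$ contribute zero to the right side of (A.1). This proves (A.1), and shows that $Q_j(x_{j-1})$ is positive semidefinite.

Let $k$ be sampled from $I_j$, and let $l\in I_j$ satisfy $|l-k|<R$. Then $t_l\in\Gamma_i$ for all $i<j$, so $\|t_l(x_{j-1}-x_0)\|_{\mathbb T}\le N^{-9}$. Translating $f\in V$ by at most $N^{-9}$ changes it by at most $2\pi N^{-8}\|f\|_2$ in $L^2$. Therefore
$$\|C_k(x_{j-1})-C_k(x_0)\|\le8\pi RN^{-8}.$$
It follows that $\|\widehat Q_j(x_0)-Q_j(x_{j-1})\|\le\varepsilon_j+1$. Since $Q_j(x_{j-1})$ is positive semidefinite, the negative part of $\widehat Q_j(x_0)$ has norm at most $\varepsilon_j+1$. This gives (A.2).

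Finally, $\|Q_j^0\|\le2RW\le b$. By (3.1), the operator $A_j/b$ is self-adjoint for $\langle\cdot,\cdot\rangle_*$, with spectrum in $[0,1]$. Since $(1-a)^2\le1-a$ on this interval,
$$\|f_{j-1}^J\|_*^2\le\|f_j^J\|_*^2-b^{-1}Q_j^0(f_j^J,f_j^J).$$
Summing over $j$ and using (3.2) proves (A.3). $\square$

Let $\mathcal A_j$ be the sigma field generated by the sample, $x_0$ and $y_1,\ldots,y_j$. From now on, $\Delta_j(h)=\Delta_j(h;y_j)$.

LEMMA A.5. *Rule (3.5) defines a probability measure whose density with respect to $\nu_j$ is at most $2$. If $h\in V$ is $\mathcal A_{j-1}$-measurable and $\|h\|_\infty\le8R$, then*
$$(A.4)\qquad E_\mu[\Delta_j(h)\mid\mathcal A_{j-1}]=-b^{-1}Q_j(x_{j-1})(h,\tilde g)+O(N^{-10}),$$
$$(A.5)\qquad E_\mu[\Delta_j(h)^2\mid\mathcal A_{j-1}]\le2Q_j(x_{j-1})(h,h).$$

PROOF. Property (b) involves at most $N^6$ pairs $(h,n)$. By Lemma A.2, each fails with $\nu_j$-probability at most $2e^{-32R}\le2N^{-32}$. Together with Lemma A.1(ii), this gives $\nu_j(E_j^c)\le N^{-18}$.

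On $E_j$, we have
$$|\Delta_j(\tilde g;y)|/b\le8R\sqrt W\,H/b=800/R\le1/2.$$
For all $y$, we have $|\Delta_j(\tilde g;y)|/b\le WH/b\le N$ and $|\Delta_j(h;y)|\le8RN$. Since $\Delta_j(\tilde g;y)$ has mean zero under $\nu_j$, the total mass of (3.5) is $1+O(N^{-17})$. The bound on the density follows, and (A.5) then follows from (A.1).

Without the indicator, the integral of $\Delta_j(h;y)$ against (3.5) is exactly $-b^{-1}Q_j(x_{j-1})(h,\tilde g)$. By the bounds just given, inserting the indicator and normalizing change this by $O(N^{-10})$. This proves (A.4). $\square$

Under $\mu$, the points $x_j$ depend on the sample, so the sampling errors $\varepsilon_j$ cannot be bounded directly. We compare $\mu$ with a law under which the construction runs backward.

LEMMA A.6. *With $\mu$-probability at least $3/4$, we have*
$$(A.6)\qquad \sum_{j=1}^B\delta_j\le b/R$$
*and*
$$(A.7)\qquad \Big|\sum_{R<k\le n,\ k\text{ irregular}}f(t_kX)\Big|\le R^4B^2\qquad\text{for all }f\in\mathcal F,\ n\le N.$$

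PROOF. Put $\Omega_0=1/(2(B+1)\rho_1)$, and define a law $P$ as follows. First draw $X$ with density $F_{\Omega_0}(\cdot-x_*)$, and set $x_B=X$. Then, for $j=B,\ldots,1$, draw $y_j$ from $\nu_j$, set $x_{j-1}=x_j-y_j$, and draw the sample in window $j$. This order is legitimate because $\nu_j$ depends only on the samples in later windows. The sample has the same law under $P$ and $\mu$, and under $P$ it is independent of $X$.

Condition on the sample, and take densities with respect to $dx_0\prod_j\nu_j(dy_j)$. The density of $P$ is $F_{\Omega_0}(x_0+\sum_jy_j-x_*)$. The density of $\mu$ is at most $2^B/(2\rho_1)$, by Lemma A.5. On the support of $\mu$, we have $|X-x_*|\le(B+1)\rho_1$, and there $F_{\Omega_0}(X-x_*)\ge4\Omega_0/\pi^2$. Hence
$$(A.8)\qquad d\mu/dP\le3(B+1)2^B\le4^B.$$

Under $P$, the sample in window $j$ is independent of everything drawn before it. Those earlier draws determine $x_{j-1}$ and the forms $C_k(x_{j-1})$, $k\in I_j$. Put $u=12RW/B$. The matrix Hoeffding inequality, with $s=B^2$, $a=4R$ and $d=2N$, shows that the conditional probability of $\{\varepsilon_j\ge uv\}$ is at most $4Ne^{-v^2}$. So the conditional expectation of $e^{\varepsilon_j/u}$ is at most
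$$1+4N\int_0^\infty e^{v-v^2}\,dv\le N^2.$$
Iterating over the windows gives $E_P\exp(\sum_j\varepsilon_j/u)\le N^{2B}\le e^{2BR}$. Since $3BRu=36R^2W$, Markov's inequality yields
$$P\Big(\sum_j\varepsilon_j>36R^2W\Big)\le e^{-BR}.$$
Outside this event, $\sum_j\delta_j\le72R^2W+2B\le R^5W$, which is (A.6).

For (A.7), condition again on the sample. Since $\Omega_0\le t_k/2$ for $k>R$, Lemma A.2 applies to the law of $X$ under $P$. By Lemma A.3 and (3.2), each inequality in (A.7) fails with probability at most
$$2\exp\Big(-\frac{R^8B^4}{2R\cdot123R^3B^3\cdot64R^2}\Big)\le2e^{-BR}.$$
There are at most $N^5$ such inequalities. By (A.8), the total failure probability under $\mu$ is at most $4^B(1+2N^5)e^{-BR}$. This is less than $1/4$ for large $N$. $\square$

PROOF OF THEOREM 2.2. Write
$$S_j(f)=\langle g_j,f\rangle_*=\sum_{i\le j}\Delta_i(f).$$
For $f\in\mathcal F$ and $J\le B$, define
$$M_J(f)=\sum_{j=1}^J\Big(\Delta_j(f_j^J)-E_\mu[\Delta_j(f_j^J)\mid\mathcal A_{j-1}]\Big).$$
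The functions $f_j^J$ are $\mathcal A_0$-measurable. So, for fixed $f$ and $J$, the summands are martingale differences.

By (3.1) and (A.3), $\|f_j^J\|_\infty\le8R$. Property (b) therefore bounds the summands by $128R^2\sqrt W=128\sqrt b/R$. By (A.2), (A.3) and (A.5), the predictable quadratic variation is at most
$$2\Big(16Rb+16R\sum_j\delta_j\Big),$$
which is at most $64Rb$ when (A.6) holds. Apply Freedman's inequality with $v=40R\sqrt b=0.4H$. The probability that (A.6) holds and $|M_J(f)|\ge0.4H$ is at most $2e^{-10R}\le2N^{-10}$. There are at most $N^5$ pairs $(f,J)$. Hence, with $\mu$-probability at least $1/2$, we have (A.6), (A.7) and
$$(A.9)\qquad |M_J(f)|\le0.4H\qquad\text{for all }f\in\mathcal F,\ J\le B.$$

On this event, we show by induction on $J$ that
$$(A.10)\qquad \|g_J\|_\infty\le H\quad\text{and}\quad|S_J(f)|\le0.7H\ \text{ for all }f\in\mathcal F.$$
The case $J=0$ is trivial. Suppose that (A.10) holds at all times before $J$. Then $\tilde g=g_{j-1}$ at every step $j\le J$. By (3.4),
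$$S_j(f_j^J)-S_{j-1}(f_{j-1}^J)=\Delta_j(f_j^J)+b^{-1}Q_j^0(f_j^J,g_{j-1}).$$
Sum over $j\le J$ and use (A.4) to obtain
$$S_J(f)=M_J(f)+\frac1b\sum_{j=1}^J\big(Q_j^0-Q_j(x_{j-1})\big)(f_j^J,g_{j-1})+O(N^{-9}).$$
By (A.2), (A.3) and (A.6), the middle term has absolute value at most
$$\frac{4\sqrt R\,H}{b}\sum_j\delta_j\le\frac{4H}{\sqrt R}\le\frac H4.$$
With (A.9), this gives $|S_J(f)|\le0.7H$. In particular, $|g_J(z)|=|S_J(K_z)|\le0.7H$ whenever $N^3z\in\mathbb Z$. Since $\|g_J'\|_\infty\le4\pi N^2$, we conclude that $\|g_J\|_\infty\le H$. This completes the induction.

Now fix $f\in\mathcal F$ and $n\le N$, and consider $\sum_{k\le n}f(t_kX)$. For $k\in I_j$, property (a) gives $|t_k(X-x_j)|\le N^{-9}$. Also, $\|f'\|_\infty\le16\pi RN$ by Bernstein's inequality. So replacing $t_kX$ by $t_kx_j$ at the regular indices changes the sum by at most $1$. The sum then has four parts:

- The regular indices in completed windows contribute at most $H$, by (A.10).
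- The regular indices in the current window contribute at most $64R^2\sqrt W$, by property (b) with $J=j$.
- The irregular indices above $R$ contribute at most $R^4B^2$, by (A.7).
- The first $R$ indices contribute at most $8R^2$.

Both $\sqrt W$ and $B^2$ are $O(N^{2/5})$. Thus, for an absolute constant $C_1$,
$$(A.11)\qquad \Big|\sum_{k\le n}f(t_kx)\Big|\le C_1R^4N^{2/5}\qquad\text{for all }f\in\mathcal F,\ n\le N$$
holds at $x=X$.

Let $\mathcal G$ be the set of $x$ that satisfy (A.11) and $|x-x_*|\le(B+1)\rho_1$. It is closed and lies within $\ell/2$ of $x_*$. We have shown that $\mu(X\in\mathcal G)\ge1/2$. By (A.8), $P(X\in\mathcal G)\ge4^{-B}/2$. The density of $X$ under $P$ is at most $\Omega_0$. So the measure of $\mathcal G$ is at least
$$4^{-B}(B+1)\rho_1\ge4^{-B}\ell/N\ge\ell\exp(-2N^{1/5}).$$

Moving $x$ by at most $N^{-8}/t_N$ changes each sum in (A.11) by at most $1$. The inequalities $T_z^-\le\mathbf 1_{[0,z)}\le T_z^+$ then give (2.2) when $Nz\in\mathbb Z$. The remaining values of $z$ follow by monotonicity, at an additional cost of at most $1$. $\square$

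PROOF OF THEOREM 2.1. Put
$$N_i=2^i,\qquad R_i=\lceil C_2N_i^\beta\log N_i\rceil,\qquad \ell_i=N_i^{-9}/a_{N_i+1}.$$
Choose $C_2\ge1$ large enough in terms of $c_0$. Then, for all large $i$, the frequencies $t_k=a_{N_i+k}$, $1\le k\le N_i$, satisfy Condition B with $N=N_i$ and $R=R_i$.

Given any interval, choose $i_0$ large and a closed subinterval of radius $\ell_{i_0}$. We build a Cantor set inside it. Given an interval of generation $i$, with center $x_*$ and radius $\ell_i$, take the set $\mathcal G$ of Theorem 2.2 and a maximal $3\ell_{i+1}$-separated subset of $\mathcal G$. The children are the closed intervals of radius $\ell_{i+1}$ centered at these points. They are disjoint, and they lie in the parent because $\ell_{i+1}\le\ell_i/2$. Their number is at least
$$(A.12)\qquad \frac{\ell_i}{6\ell_{i+1}}\exp(-2N_i^{1/5}).$$

Since $\ell_{i+1}\le N_i^{-8}/a_{2N_i}$, every point of a child satisfies (2.2) for the indices in $(N_i,2N_i]$. So every $x$ in the Cantor set satisfies, for $N_i<N\le2N_i$,
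$$ND_N(x)\le N_{i_0}+C\sum_{i_0\le i'\le i}R_{i'}^4N_{i'}^{2/5}=O\big(N^{2/5+4\beta}\log^4N\big).$$
This is (2.1).

Finally, distribute a unit mass on the Cantor set by dividing the mass of each interval equally among its children. By (A.12), an interval of generation $i+1$ has mass at most $\ell_{i+1}\exp(C_3N_i^{1/5})$, where $C_3$ does not depend on $i$. An interval of length $r\in[\ell_{i+1},\ell_i]$ meets at most $3r/\ell_{i+1}$ intervals of that generation. Its mass is therefore at most $3r\exp(C_3N_i^{1/5})$.

By Condition A, $\log(1/r)\ge\log(1/\ell_i)\ge c_1N_i^{1-\beta}$ for some $c_1>0$ and all large $i$. Hence the mass is $O(r^{1-\eta})$ for every $\eta>0$. By the mass distribution principle, the Cantor set has Hausdorff dimension one. $\square$
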